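\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cng}{\operatorname{cong}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cmin}{c_{\min}}
\newcommand{\cmax}{c_{\max}}
\newcommand{\fn}[1]{\textup{\textsc{#1}}}
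\setlist{itemsep=2pt,topsep=3pt}

\begin{document}
\title{Incremental Approximate Maximum Flow in Near-Linear Time\\ via Insertion-Only Vertex Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $(1-\eps)$-approximate maximum $s$-$t$ flow in an undirected, capacitated graph can be maintained through $m$ edge insertions in $\tO(m/\eps^3)$ total time. The algorithm is randomized and is correct with high probability against an adversary that sees the flow. For constant $\eps$, the amortized update time is thus polylogarithmic on all undirected graphs. Earlier algorithms either lose a factor of $m^{o(1)}$, or reach polylogarithmic update time only when the graph is dense or the flow is small.

The main ingredient is a vertex sparsifier of an incremental graph that itself undergoes only insertions. Over the entire update sequence it creates only $\tO(m/K)$ vertices, and its loss in quality is polylogarithmic and independent of $K$. This allows a recursion that removes the loss at every level while the total size of the instances decreases geometrically.
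\end{abstract}

\section{Introduction}
\label{sec:intro}

The complexity of the static maximum $s$-$t$ flow problem is by now understood up to lower order factors. An exact maximum flow in a graph with $n$ vertices and $m$ edges can be computed in $m^{1+o(1)}$ time~\cite{CKL22}. In undirected graphs, a $(1-\eps)$-approximate flow can be computed in $\tO(m/\eps)$ time~\cite{She13,KLOS14,Pen16,She17}.\footnote{Capacities are integers between $1$ and $U$. The notation $\tO(\cdot)$ hides factors polylogarithmic in $nmU/\eps$, and $\tO_\eps(\cdot)$ also hides factors polynomial in $1/\eps$. Earlier results are quoted for polynomially bounded $U$.}

In the \emph{incremental} setting, edges arrive one at a time and a flow has to be available after each arrival. Exact solutions require polynomial update time under standard hypotheses~\cite{Dah16,SW26}, so most work concerns $(1-\eps)$-approximations. It falls into two groups, which are summarized in Table~\ref{tab:results}.

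The first group combines continuous optimization with data structures for min-ratio cycles~\cite{BLS23,BCK24,CKL24}. It culminates in the deterministic algorithm of Chen, Kyng, Liu, Meierhans and Probst Gutenberg~\cite{CKL24}, which takes $m^{1+o(1)}/\eps$ total time even on directed graphs. These data structures are hierarchies whose losses multiply from level to level, and this is the source of the factor $m^{o(1)}$.

The second group avoids this factor by sparsifying edges. Goranci, Henzinger, R\"acke and Sricharan~\cite{GHRS25} obtained total time $\tO(m+nF^*/\eps)$ on undirected, uncapacitated graphs, where $F^*$ is the final flow value. Kravchenko and Probst Gutenberg~\cite{KP26} obtained $\tO_\eps(n^2)$ with capacities, and Goranci, Kyng, Probst Gutenberg, Zhao and Z\"ocklein~\cite{GKP26a} extended this bound to the flow values between all pairs. The last two results also hold for deletions. None of these bounds is near-linear for general sparse graphs. Running~\cite{CKL24} on an online edge sparsifier, such as that of~\cite{GKP26b}, does not help there either, since a sparse graph has no edges to spare. The question posed in~\cite{GHRS25} therefore remained open for general undirected graphs:

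\begin{center}
\fbox{\parbox{0.88\textwidth}{\centering Can a $(1-\eps)$-approximate maximum flow be maintained under edge insertions in polylogarithmic time per insertion?}}
\end{center}

We show that it can, with no assumption on the density or the flow value, and with capacities.

\begin{theorem}
\label{thm:main}
For every $\eps\in(0,1)$, there is a randomized algorithm that explicitly maintains a $(1-\eps)$-approximate maximum $s$-$t$ flow in an undirected, capacitated multigraph undergoing $m$ edge insertions, in total time $\tO(m/\eps^3)$. It is correct with high probability against an output-adaptive adversary.
\end{theorem}

For $\eps^{-1}$ at most polylogarithmic, this is optimal up to logarithmic factors. Once the average degree exceeds $\eps^{-4}$, we can also match the linear dependence on $1/\eps$ of~\cite{CKL24,GHRS25}.

\begin{corollary}
\label{cor:dense}
If $m$, $U$ and $1/\eps$ are polynomially bounded in $n$, the same guarantee can be achieved in total time $\tO(m/\eps+n/\eps^5)$.
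\end{corollary}

We do not obtain $\tO(m/\eps)$ for the sparsest graphs, so earlier bounds can be better when $\eps$ is very small. The exponent of the logarithm is a large constant that we have not optimized. An extension of Theorem~\ref{thm:main} to directed graphs would, by repeated application to the residual graph, give a near-linear time algorithm for static exact maximum flow, which to our knowledge is open.

\begin{table}[t]
\centering\small
\begin{tabular}{lcccl}
\toprule
\textbf{Total update time} & \textbf{Flow/Value} & \textbf{Directed} & \textbf{Capacitated} & \textbf{Reference}\\
\midrule
$m^{3/2+o(1)}\eps^{-1/2}$ & Flow & Yes & No & \cite{GH23}\\
$m^{1+o(1)}n^{1/2}\eps^{-1}$ & Flow & Yes & Yes & \cite{BLS23}\\
$m^{1+o(1)}\eps^{-3}$ & Flow & No & Yes & \cite{BCK24}\\
$m^{1+o(1)}\eps^{-1}$ & Flow & Yes & Yes & \cite{CKL24}\\
\midrule
$\tO(m+nF^*\eps^{-1})$ & Flow & No & No & \cite{GHRS25}\\
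$\tO_\eps(n^2)$ & Flow & No & Yes & \cite{KP26}\\
$\tO(n^2\eps^{-7})$ & Value (all pairs) & No & Yes & \cite{GKP26a}\\
\midrule
$\tO(m\eps^{-3})$ & Flow & No & Yes & Theorem~\ref{thm:main}\\
$\tO(m\eps^{-1}+n\eps^{-5})$ & Flow & No & Yes & Corollary~\ref{cor:dense}\\
\bottomrule
\end{tabular}
\caption{Incremental $(1-\eps)$-approximate maximum flow. The two $n^2$ bounds assume $m=\tO(n^2)$.}
\label{tab:results}
\end{table}

\subsection{Technical Overview}
\label{sec:overview}

We follow the plan by which Peng~\cite{Pen16} removed the factor $m^{o(1)}$ from static approximate maximum flow: shrink the graph, recurse, and restore the accuracy at every level so that losses do not multiply. Both the shrinking and the restoring have to be done differently under insertions.

We work with a more general problem, in which each edge has a \emph{gain} per unit of flow and we seek a circulation of maximum gain. This problem is its own residual problem. Suppose that a \emph{detector} can tell, up to a factor $\alpha$, when the optimum crosses a threshold. When it does, a static algorithm finds a circulation of roughly that gain. We add this circulation to our solution, penalize the congested edges by changing their gains, and start a new detector. Insertions never invalidate a circulation, so $\tO(\alpha^2/\eps^2)$ rounds give accuracy $1+\eps$. This is the familiar $\ell_\infty$ descent of~\cite{She13,KLOS14}; a reduction to a sequence of incremental residual problems also underlies~\cite{BCK24}.

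It is therefore enough to build a detector from a recursive instance that is smaller by a factor well above $\alpha^2$. Here ``smaller'' refers to the \emph{total number of updates}, and this is the difficulty. Dynamic versions of $j$-trees~\cite{Mad10,CKL22} and expander hierarchies~\cite{GRST21} keep a graph that is small at each moment, but every update may be passed down to it. We need almost all insertions to have no effect on the next level. Sampling reduces the number of edge insertions to roughly the number of vertices. The real task is thus to create few vertices over the whole sequence, without ever deleting an edge.

We do this by a local exchange process. At each distance scale, each vertex owns boxes of $K$ colored particles, and each box starts with a color of its own. Two nearby boxes swap particles whenever some color is much more frequent in one than in the other. An entropy potential, as in the cut-matching game of~\cite{KKOV07}, shows that the average particle moves only $O(\log K)$ times. This count does not depend on how the graph or its metric changes, which is what makes the process suitable for insertions. We measure distance by lengths that grow exponentially with the load, as in online routing~\cite{AAP93}, so the swaps have polylogarithmic congestion.

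When no swap is possible, there are two cases. If a box has few colors, all boxes near it share its frequent colors. Its neighborhood then has at most $K$ vertices, and we can solve the problem there directly. If all boxes of a vertex have many colors, the vertex has low-congestion routes to the origins of all these colors. It attaches itself to the one of smallest random rank and moves on to the next smaller scale. Only about a $1/K$ fraction of the colors are ever chosen, and they are the vertices of the sparsifier. To prove that nothing is lost we use a hierarchical low-diameter decomposition. It appears only in the analysis, so we never have to maintain it.

The process costs $K^{O(1)}$ time per edge, up to logarithms, but its loss is independent of $K$. A sufficiently large polylogarithmic $K$ thus pays for all the rounds. Section~\ref{sec:flow} gives the recursion, Section~\ref{sec:vertex} the vertex sparsifier, and Section~\ref{sec:edge} the edge sampling. The latter uses incremental Nagamochi--Ibaraki forests as in~\cite{GHRS25}, with an additional test that accounts for gains.

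\section{Preliminaries}
\label{sec:prelim}

\subsection{Graphs and flows}

\paragraph*{Flows}
Graphs are undirected and may have parallel edges and loops. Each edge $e=(u,v)$ has a capacity $c_e>0$ and a reference orientation. A flow is a vector $f\in\R^E$, where a negative entry means flow against the orientation. Its congestion is $\cng(f)=\max_e|f_e|/c_e$, and it is \emph{feasible} if $\cng(f)\le1$. Its \emph{imbalance} $B^\top f\in\R^V$ lists the net inflow at each vertex. A circulation has zero imbalance, and an $s$-$t$ flow has zero imbalance outside $\{s,t\}$. A feasible $s$-$t$ flow is $(1-\eps)$-approximate if its value is at least $1-\eps$ times the maximum.

\paragraph*{Model}
The graph starts empty, and a vertex is created with its first edge. We assume that $m$ and $U$ are known; otherwise we restart whenever an estimate doubles. We count arithmetic operations on real numbers at unit cost, and $\log$ has base two. An \emph{output-adaptive} adversary chooses each insertion after seeing all flows output so far. High probability means probability at least $1-(nm)^{-a}$ for any desired constant $a$.

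\subsection{Gains and potentials}

An \emph{instance} is a capacitated graph $G$ with a gain $g_e\in\R$ on each edge. The gain $g(P)$ of a walk $P$ is the sum of the gains of its edges, with a minus sign for each backward traversal. For a potential $y\in\R^V$ and a walk $P$ from $u$ to $v$, let
\[
\res_y(P)=g(P)-(y(v)-y(u)),\qquad \cost_G(y)=\sum_e c_e\,|\res_y(e)|.
\]
Residuals add up under concatenation and change sign under reversal.

\begin{definition}[Value]
The value of an instance is
\[
\val(G)=\max\{g^\top f: f\text{ is a feasible circulation}\}=\min_y\cost_G(y).
\]
We write $\val(G,g)$ when the gains need to be named.
\end{definition}

The equality is linear programming duality. For optimal $f$ and $y$ we have $f_e\res_y(e)=c_e|\res_y(e)|$ on every edge. Replacing $g$ by $\res_y$ does not change the gain of any circulation. The value does not decrease when edges are inserted or capacities are raised.

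\begin{definition}[Embedding]
An embedding of an instance $H$ into $G$ maps vertices to vertices, and maps each edge to a walk of the same gain between the images of its ends. The \emph{traffic} on $e\in E(G)$ is the total capacity of the edges of $H$ whose walks use $e$, counted with multiplicity.
\end{definition}

\begin{lemma}
\label{lem:embed}
If a random instance $H$ embeds into $G$ with expected traffic at most $\kappa c_e$ on each edge $e$, then $\E[\val(H)]\le\kappa\val(G)$.
\end{lemma}
\begin{proof}
Pull back an optimal potential $y$ of $G$ to $H$. By the triangle inequality, its cost is at most the sum over $e$ of $|\res_y(e)|$ times the traffic on $e$.
\end{proof}

\paragraph*{Admissible instances}
We fix $L=C\lceil\log(nmU/\eps)\rceil^2$, where $n,m,U,\eps$ are the parameters of the original input and $C$ is a large constant. The value of $L$ stays the same throughout the recursion. An incremental instance comes with a bound on its final number of edges, called its \emph{size}, and an interval $[\cmin,\cmax]$ containing its capacities. Its \emph{range} is $\cmax/\cmin$. It is \emph{admissible} if its size and range are at most $2^L$. All exponents written as $O(1)$ are absolute constants.

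\subsection{Tools}

We use three standard facts. Proofs of the first two are recalled in Appendix~\ref{app:tools}.

\begin{fact}[Multiplicative weights]
\label{fact:mwu}
For $\eta\in(0,1]$ and $x\in\R^N$, let $\pi_\eta(x)_i=\sinh(\eta x_i)/\sum_k\cosh(\eta x_k)$. Then $\|\pi_\eta(x)\|_1\le1$, and all $x_1,\dots,x_T\in[-1,1]^N$ satisfy
\[
\sum_{j=1}^T\pi_\eta(x_1+\dots+x_{j-1})^\top x_j\ \ge\ \|x_1+\dots+x_T\|_\infty-\eta T-\frac{\ln(2N)}{\eta}.
\]
\end{fact}

\begin{fact}[Low-diameter decomposition~\cite{Bar96}]
\label{fact:ldd}
Let $r>0$. A graph with at most $N$ vertices and positive edge lengths $\ell_e$ has a random vertex partition in which every part induces a subgraph of diameter at most $r$, and every edge $e$ joins different parts with probability at most $4\ln(2N)\,\ell_e/r$.
\end{fact}

\begin{fact}[Cut counting~\cite{KS96}]
\label{fact:cuts}
For every integer $a\ge1$, a $\kappa$-edge-connected multigraph on at most $N$ vertices has at most $N^{2a}$ cuts with at most $a\kappa$ edges.
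\end{fact}

\section{Incremental Maximum Flow}
\label{sec:flow}

In this section we prove Theorem~\ref{thm:main} from the following three statements. They are proved in Section~\ref{sec:vertex}, Section~\ref{sec:edge} and Appendix~\ref{app:static}, respectively. The numbered guarantees refer to any fixed insertion sequence and any fixed time.

\begin{theorem}[Vertex sparsification]
\label{thm:vertex}
Let $G$ be an admissible incremental instance of size $m$, and let $K$ be an even integer with $4\le K\le2^L$. In total time $m(KL)^{O(1)}$, one can maintain a number $\loc\ge0$ and a random instance $H$ that undergoes only insertions, such that for some $\gamma=L^{O(1)}$ independent of $K$:
\begin{enumerate}[label=(\roman*)]
\item $\val(G)\le\gamma\,(\loc+\val(H))$ always;
\item $\loc\le\gamma\val(G)$ always, and $\E[\val(H)]\le\gamma\val(G)$;
\item $\E|V(H)|\le\gamma m/K$.
\end{enumerate}
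The instance $H$ has size $m(KL)^{O(1)}$, and its range is at most $(mKL)^{O(1)}$ times that of $G$.
\end{theorem}

\begin{lemma}[Edge sparsification]
\label{lem:edge}
Let $H$ be an admissible incremental instance of size $M$, and let $\theta>0$. There is an algorithm with total time $ML^{O(1)}$ that maintains a random instance $J$ undergoing only insertions, and may raise a flag, such that for some $\gamma=L^{O(1)}$:
\begin{enumerate}[label=(\roman*)]
\item if $\val(H)\ge\theta$, then with probability at least $1-2^{-L}$ the flag has been raised or $\val(J)\ge\theta/4$;
\item $\E[\val(J)]\le\val(H)$, and the flag has been raised with probability at most $\gamma\val(H)/\theta$;
\item $\E|E(J)|\le\gamma|V(H)|$.
\end{enumerate}
The range of $J$ is at most $4M$ times that of $H$.
\end{lemma}

\begin{lemma}[Static approximation]
\label{lem:static}
Given an admissible instance $G$ of size $m$, one can compute in time $mL^{O(1)}$ a feasible circulation whose gain is at least $\val(G)/\gamma$ with probability at least $7/8$, for some $\gamma=O(L)$.
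\end{lemma}

Fix one integer $\gamma=L^{O(1)}$ that works for all three statements, and set
\[
\alpha=128\gamma^3,\qquad T_\eps=\lceil16L(\alpha\gamma/\eps)^2\rceil,\qquad K=64\gamma^2T_1=L^{O(1)}.
\]
The algorithm consists of two procedures that call each other. \fn{Monitor} (Algorithm~\ref{alg:monitor}) should return a feasible circulation of gain at least $\tau$ by the time the value reaches $(1+\eps)\tau$. \fn{Detector} (Algorithm~\ref{alg:detector}) should raise an alarm by the time the value reaches $\theta$, and is unlikely to do so while the value is below $\theta/\alpha$. Every call uses fresh randomness. A call first processes the edges already present, in their order of arrival, and then waits for new ones. All work triggered by an insertion, including new calls, is completed before the next insertion.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\fn{Monitor}(G,m,\tau,\eps)$, for an instance $G$ of size $m$ with gains $g$}
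\label{alg:monitor}
$\delta\gets\eps/(\alpha\gamma)$,\quad $f\gets0\in\R^m$\;
\For{at most $4T_\eps$ rounds}{
 $p\gets\pi_{\delta/2}\big((f_e/c_e)_e\big)$ and $g'_e\gets g_e-\tau p_e/c_e$ \tcp*{$f_e=p_e=0$ on future edges}
 run $\fn{Detector}((G,g'),m,\eps\tau)$ until it raises its alarm\;
 compute a circulation $\Delta$ for the current $(G,g')$ by Lemma~\ref{lem:static}\;
 \lIf{$g'^\top\Delta\ge\delta\tau$}{$f\gets f+\Delta$, and call the round \emph{successful}}
 \lIf{$T_\eps$ rounds have been successful}{\Return $f/\cng(f)$}
}
give up, and ignore all further insertions\;
\end{algorithm}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\fn{Detector}(G,m,\theta)$}
\label{alg:detector}
$\theta'\gets\theta/(2\gamma)$,\quad $m'\gets\lfloor8\gamma^2m/K\rfloor$\;
maintain $\loc$ and $H$ from $G$ by Theorem~\ref{thm:vertex}\;
maintain $J$ from $H$ by Lemma~\ref{lem:edge} with parameter $\theta'$\;
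\lIf{$m'\ge1$}{run $\fn{Monitor}(J,m',\theta'/8,1)$ on the first $m'$ edges of $J$}
raise the alarm and stop as soon as $\loc\ge\theta'$, or the flag is raised, or $|E(J)|>m'$, or the monitor returns\;
\end{algorithm}

To maintain an $s$-$t$ flow, give every input edge gain $0$, and start with one additional edge $(t,s)$ of gain $1$ and capacity $2mU$. The value of this instance is the maximum flow value. Deleting the additional edge turns a circulation of gain $F$ into an $s$-$t$ flow of value $F$.

\begin{definition}[Phase]
\label{def:phase}
The algorithm starts with the zero flow and $\tau=1/2$. A \emph{phase} is one run of $\fn{Monitor}(G,m+1,\tau,\eps/2)$. When it returns, its output replaces the maintained flow, $\tau$ is multiplied by $1+\eps/2$, and the next phase begins.
\end{definition}

\subsection{Running time}

\begin{lemma}
\label{lem:time}
All instances in the recursion are admissible. A detector of size $m$ takes total time $mL^{O(1)}$, and a monitor of size $m$ and accuracy $\eps$ takes total time $mL^{O(1)}/\eps^2$.
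\end{lemma}
\begin{proof}
Through its monitor, a detector of size $m$ starts at most $4T_1$ detectors of size $m'$. By the choice of $K$,
\begin{equation}
\label{eq:shrink}
4T_1m'\le m/2.
\end{equation}
Let $\lambda=\sqrt{L/C}$. The recursion has depth $O(\lambda)$. The logarithm of every size is $O(\lambda+\log L)$, and each level adds $O(\lambda+\log L)$ to the logarithm of the range. For large $C$, all sizes and ranges, and $K$, are therefore at most $2^L$.

Apart from the detectors that it starts, a detector of size $m$ and its monitor take time $m(KL)^{O(1)}=mL^{O(1)}$. By~\eqref{eq:shrink}, the sizes of all detectors in its recursion tree sum to at most $2m$. This gives the first time bound. A monitor makes at most $4T_\eps=L^{O(1)}/\eps^2$ calls to a detector and to Lemma~\ref{lem:static}, which gives the second.
\end{proof}

\subsection{Correctness}

We first show that the output of a monitor is always valid.

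\begin{lemma}
\label{lem:sound}
If a monitor returns, its output is a feasible circulation of gain at least $\tau$.
\end{lemma}
\begin{proof}
Let $T=T_\eps$. Let $p_j$ and $\Delta_j$ be the vectors of the $j$th successful round, and let $x_j=(\Delta_{j,e}/c_e)_e\in[-1,1]^m$. Success means that $g^\top\Delta_j\ge\tau(p_j^\top x_j+\delta)$. Summing and using Fact~\ref{fact:mwu},
\[
g^\top f\ge\tau\Big(\cng(f)+\frac{\delta T}{2}-\frac{2\ln(2m)}{\delta}\Big)>\tau\cng(f),
\]
since $T\ge16L/\delta^2$ and $\ln(2m)\le2L$. In particular $f\ne0$, and the claim follows.
\end{proof}

In the next two lemmas, the insertion sequence is fixed in advance.

\begin{lemma}
\label{lem:early}
A detector raises its alarm while $\val(G)<\theta/\alpha$ with probability at most $3/8$.
\end{lemma}
\begin{proof}
Consider the last time at which $\val(G)<\theta/\alpha$, and let both sparsifiers run until then regardless of the alarm. Up to this time $\loc\le\gamma\theta/\alpha<\theta'$. At this time
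\[
\E[\val(J)]\le\E[\val(H)]\le\gamma\theta/\alpha,\qquad \E|E(J)|\le\gamma^2m/K.
\]
The flag has been raised with probability at most $\gamma\,\E[\val(H)]/\theta'\le2\gamma^3/\alpha\le1/8$. By Markov's inequality, $|E(J)|>m'$ with probability at most $1/8$. By Lemma~\ref{lem:sound}, the monitor can have returned only if $\val(J)\ge\theta'/8$, which has probability at most $16\gamma^2/\alpha\le1/8$.
\end{proof}

A detector is \emph{late} if it has not raised its alarm after processing an insertion with $\val(G)\ge\theta$. A monitor is \emph{late} if it has not returned after processing an insertion with $\val(G)\ge(1+\eps)\tau$.

\begin{lemma}
\label{lem:late}
A detector of size $m$ is late with probability at most $4m2^{-L}$. A monitor of size $m$ is late with probability at most $(1+16T_\eps m)2^{-L}$.
\end{lemma}
\begin{proof}
We use induction on $m$, treating the detector first. Consider the first time at which $\val(G)\ge\theta$, and again let the sparsifiers run until then. By Theorem~\ref{thm:vertex}(i), $\loc\ge\theta'$ or $\val(H)\ge\theta'$. The first case triggers the alarm. In the second, except with probability $2^{-L}$, the flag is raised or $\val(J)\ge\theta'/4$. If $\val(J)\ge\theta'/4$, then $|E(J)|>m'$, or the monitor has returned, or the monitor is late. (For $m'=0$ the first alternative holds.) The input of the monitor is independent of its own randomness. By induction and~\eqref{eq:shrink}, the detector is late with probability at most $(2+16T_1m')2^{-L}\le4m2^{-L}$.

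Now consider a monitor. Conditioned on the earlier rounds, $g'$ is fixed on all present and future edges, so the detector of a round sees a fixed sequence. If the round ends when $\val(G,g')\ge\eps\tau/\alpha$ and the static algorithm succeeds, then the round is successful. By Lemmas~\ref{lem:static} and~\ref{lem:early}, a round therefore ends unsuccessfully with conditional probability at most $1/2$. Giving up requires more than $3T_\eps$ such rounds out of $4T_\eps$. By the Azuma--Hoeffding inequality, this has probability at most $e^{-T_\eps/2}\le2^{-L}$.

In every round $\sum_ec_e|g_e-g'_e|=\tau\|p\|_1\le\tau$, so $\val(G,g)\le\val(G,g')+\tau$. If the monitor is late and has not given up, then $\val(G,g')\ge\eps\tau$ and its current detector is late. A union bound over the rounds finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:sound}, a phase can end only if $\tau\le mU$. There are thus $O(L/\eps)$ phases, and Lemma~\ref{lem:time} gives total time $mL^{O(1)}/\eps^3$.

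Condition on the coins of the adversary and on everything before a given phase. The output does not change during the phase. Until the phase ends, the insertions therefore agree with the fixed sequence that the adversary would produce if the output never changed again. Hence Lemma~\ref{lem:late} applies to each phase, and with probability at least $1-2^{-L/2}$ none of their monitors is late.

Assume this, and let $F$ and $F^*$ be the maintained and the maximum flow value after some insertion. Then $F^*<(1+\eps/2)\tau$. In the first phase this gives $F^*=0$, by integrality. In every later phase $F\ge\tau/(1+\eps/2)$ by Lemma~\ref{lem:sound}, so $F\ge(1+\eps/2)^{-2}F^*\ge(1-\eps)F^*$.
\end{proof}

\section{Incremental vertex sparsification}
\label{sec:vertex}

In this section we prove Theorem~\ref{thm:vertex}.

We may assume that $G$ has maximum degree three and no loops. Indeed, for each inserted edge we can create a new copy of each of its ends and insert the edge between these copies. Each new copy is joined to the previous copy of the same vertex, if there is one, by an edge of gain $0$ and capacity $2m\cmax$. Feasible circulations of the two instances correspond to each other with the same gain. From now on $m$ and $\cmax$ refer to the new instance. Its size has at most tripled, and the logarithms of its size and range are $O(L)$.

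\subsection{The exchange process}
\label{sec:process}

Let $r_i=2^i/\cmax$, and let $S=O(L)$ be the least integer with $r_S\ge2m/\cmin$. Set
\[
\Lambda=8S\lceil\log K\rceil,\qquad\Gamma=16\Lambda.
\]
Both are $O(L^2)$. Each edge has a number $\load_e$, initially $0$, which determines its \emph{weight} and \emph{length}
\[
\omega_e=2^{\lfloor\load_e/(\Gamma c_e)\rfloor},\qquad\ell_e=\omega_e/c_e.
\]
Let $d(v)$ be the least power of two that is at least $\sum_{e\ni v}\omega_e$.

Each vertex $v$ has a \emph{level} $\lev(v)\in\{0,\dots,S\}$. It owns $d(v)$ \emph{boxes} of each \emph{scale} $i\in\{1,\dots,S\}$. A box always holds $K$ colored \emph{particles}, and $n_{b,z}$ denotes the number of particles of color $z$ in box $b$. To \emph{fill} a box at $v$ is to discard its contents and put in $K$ new particles of one new color. We call $v$ the \emph{home} of this color. The color and its particles inherit the scale of the box. The \emph{trail} $P_p$ of a particle $p$ is the walk that it has traveled from its home. A particle of scale $i$ has \emph{mass} $\mu_p=1/(Kr_i)$.

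\begin{definition}[Diverse and close boxes]
A box is \emph{diverse} if it contains at least $K/2$ colors. Two boxes of scale $i$ are \emph{close} if their owners are joined by a path of length at most $r_i$ on which every vertex, including the ends, has level at most $i$. The path may consist of a single vertex.
\end{definition}

The process is given in Algorithm~\ref{alg:process}. Resets are executed as soon as they are triggered. After each insertion, we apply swaps and harvests until neither is possible, and then call the state \emph{stable}. All choices are made deterministically.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{The rules of the exchange process}
\label{alg:process}
\textbf{Reset.} This is triggered at $v$ when $v$ is created, when $d(v)$ changes, and when $v$ has been an end of $\Lambda Kd(v)$ swaps since its last reset. Set $\lev(v)\gets S$ and fill all $Sd(v)$ boxes of $v$.\;
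\BlankLine
\textbf{Swap.} Let $a,b$ be close boxes of scale $i$, with witnessing path $P$, and suppose that $n_{a,z}\ge2(n_{b,z}+1)$ for some color $z$. Choose a color $z'$ with $n_{b,z'}>n_{a,z'}$. Move one particle of color $z$ from $a$ to $b$ along $P$, and one of color $z'$ in the opposite direction. Add $1/(Kr_i)$, the \emph{mass} of the swap, to $\load_e$ for each $e\in P$.\;
\BlankLine
\textbf{Harvest.} Suppose that $\lev(v)=i\ge1$ and all boxes of scale $i$ at $v$ are diverse. From each of them, set aside $K/2$ particles of distinct colors as a \emph{bundle} of $v$, of weight $1/r_i$. Fill these boxes and set $\lev(v)\gets i-1$.\;
\end{algorithm}

The color $z'$ in a swap exists because both boxes hold $K$ particles. Bundles are kept forever, also across resets.

\begin{lemma}
\label{lem:count}
At all times $\sum_e\omega_e\le2m$ and $\load_e\le\Gamma\log(4m)\,c_e$. In total there are at most $8\Lambda Km$ swaps, $64Sm$ colors and $32Sm$ bundles.
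\end{lemma}
\begin{proof}
Stop the process after any finite number of operations. Let $W$ be the number of swaps so far, and let $\Omega=\sum_e\omega_e$. An \emph{epoch} of $v$ lasts from one reset of $v$ to the next, and $d(v)$ is constant during it. Let $N$ be the sum of these values $d(v)$ over all epochs begun so far, at all vertices. An epoch has at most $S$ harvests. Hence there have been at most $2SN$ fillings and $SN$ bundles.

Consider the nonnegative potential $\sum_{b,z}\log(n_{b,z}!)$. A filling raises it by at most $K\log K$. A swap changes it by
\[
\log\frac{n_{b,z}+1}{n_{a,z}}+\log\frac{n_{a,z'}+1}{n_{b,z'}}\le-1.
\]
Thus $W\le2SNK\log K\le\Lambda KN/4$.

Each swap has at most two ends, so the epochs that reached their limit of swaps contribute at most $2W/(\Lambda K)\le N/2$ to $N$. Any other epoch is the latest one of its vertex with that value of $d(v)$. As $d(v)$ is a nondecreasing power of two, these epochs contribute at most $2\sum_vd(v)\le8\Omega$. Therefore $N\le16\Omega$ and $W\le4\Lambda K\Omega$.

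Finally let $\psi_e=2^{\load_e/(\Gamma c_e)}$, so that $\omega_e\le\psi_e<2\omega_e$. An edge on the path of a swap of scale $i$ has $1/c_e\le\ell_e\le r_i$. The exponent of $\psi_e$ thus grows by $x=1/(K\Gamma r_ic_e)\le1$. Since $2^x\le1+x$, the number $\psi_e$ grows by at most $2\ell_e/(K\Gamma r_i)$. Summed over the path, this is at most $2/(K\Gamma)$. Hence
\[
\Omega\le m+\frac{2W}{K\Gamma}\le m+\frac{\Omega}{2}.
\]
So $\Omega\le2m$ and $N\le32m$. All claims follow, the bound on the load from $\omega_e\le2m$.
\end{proof}

In particular, a stable state is always reached. Each swap moves two particles, so summing over all particles ever created gives
\begin{equation}
\label{eq:trails}
\sum_p\mu_p\cdot(\text{number of times $P_p$ uses $e$})=2\,\load_e\le L^{O(1)}c_e.
\end{equation}

\begin{lemma}
\label{lem:implement}
The process can be implemented in total time $m(KL)^{O(1)}$, with each particle storing the gain of its trail.
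\end{lemma}
\begin{proof}
Resets and harvests are detected with counters. To find swaps, we keep a queue of the boxes $a$ that lack a \emph{certificate} stating that no swap has $a$ as its first box. Let $a$ be in the queue, with scale $i$ and owner $u$. If $\lev(u)>i$ or no color occurs twice in $a$, we certify $a$ until its contents or $\lev(u)$ change.

Otherwise we run Dijkstra's algorithm from $u$ on the vertices of level at most $i$. We list the boxes of scale $i$ within distance $r_i$, and stop early if $K+1$ have been listed. Every vertex owns such a box and has degree at most three, so this takes $K^{O(1)}$ time. If a listed box permits a swap, we perform it and leave $a$ in the queue. If none does, then a color that occurs twice in $a$ occurs in every listed box. A color has only $K$ particles, so the search did not stop early, and the list is complete.

In this last case we certify $a$ until the owner of a listed box, or a neighbor of such an owner, is \emph{touched}. A vertex is touched when it receives an edge, or when its level or the contents of its boxes change. Lengths only grow, so no further box can become close to $a$ before then.

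If a current certificate of scale $i$ lists the boxes of $v$, then its box shares a color with the first box of scale $i$ at $v$. At most $K^2$ boxes do so. Storing each certificate at the owners it lists, a touch therefore finds and cancels at most $4SK^2$ such certificates. In the notation of the previous proof, there are $O(m+W+SN)$ touches. Certificates of the first kind are cancelled $O(W+S^2N)$ times. Every search yields a swap or a certificate, so there are $m(KL)^{O(1)}$ searches in total.
\end{proof}

\subsection{The sparsifier}
\label{sec:sparsifier}

We now define $\loc$ and $H$. Neither has any influence on the process.

\paragraph*{Local instances}
For each color $z$, say of scale $i$, we define an instance $I_z$. Its vertices are a hub $o_z$ and the vertices of $G$ that currently have a particle of color $z$ in a box. It has two kinds of edges.
\begin{itemize}
\item For each particle $p$ of color $z$ in a box at $v$, there is an edge $(o_z,v)$ of gain $g(P_p)$ and capacity $\mu_p$.
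\item For each edge $e=(u,v)$ of $G$ with both ends in $I_z$, there is a copy of $e$ of gain $g_e$ and capacity $c_en_{b,z}/K$, where $b$ is the first box of scale $i$ at $u$. Copies of capacity zero are omitted.
\end{itemize}
We set $\loc=\sum_z\val(I_z)$. Each $I_z$ has $O(K)$ edges, so its value can be computed in $K^{O(1)}$ time by a strongly polynomial minimum-cost circulation algorithm~\cite{Tar85}. A swap, a filling or an insertion changes $O(SK)$ local instances. Thus $\loc$ can be maintained in total time $m(KL)^{O(1)}$.

\paragraph*{Anchors}
Each color receives an independent uniform \emph{rank} in $[0,1]$. Let $X(v)$ be the total weight of the bundles of $v$. Right after its first harvest, $v$ chooses an \emph{anchor}. It replaces the anchor whenever $X(v)$ has at least doubled since the last choice. To choose an anchor $A$, it picks one of its bundles with probability proportional to weight, and takes the particle in this bundle whose color has the smallest rank. Let $z_A$ and $P_A$ be the color and trail of this particle, and let $x_A$ be the value of $X(v)$ at that moment.

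While $A$ is current we have $x_A\le X(v)<2x_A$. Since $1/r_S\le x_A\le32Sm/r_1$, each vertex has $O(L)$ anchors over time.

\paragraph*{Links}
Let $A,A'$ be anchors of $u,v$, and let $P$ be a path from $u$ to $v$. To \emph{link $A$ to $A'$ along $P$} is to insert into $H$ an edge $(z_A,z_{A'})$ of gain $g(P_A)+g(P)-g(P_{A'})$. The instance $H$ consists of the following links.
\begin{enumerate}[label=(L\arabic*)]
\item For each swap of scale $i<S$, link the current anchors of its ends along its path. The capacity is the mass of the swap. (Both ends have level below $S$, so they have anchors.)
\item When an anchor $A$ is replaced by $A'$, link them along the empty path with capacity $x_A$.
\item When an edge $e$ is inserted, and whenever one of its ends chooses an anchor, link the current anchors $A,A'$ of its ends along $e$, provided that both exist. The capacity is $\min\{c_e,x_A,x_{A'}\}$.
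\end{enumerate}
Links are never removed. There are $O(\Lambda Km+Lm)$ of them, with capacities between $\cmin/(4Km)$ and $16Sm\,\cmax$. This proves the claims of Theorem~\ref{thm:vertex} on time, size and range. Note that the numbers $x_A$, and the times and capacities of the links, are not random.

The purpose of the limit on swaps per epoch is the following bound.

\begin{lemma}
\label{lem:degree}
Let $A$ be an anchor of $v$. The swaps of scale below $S$ that have an end at $v$ and occur while $A$ or an earlier anchor is current have total mass at most $4\Lambda x_A$.
\end{lemma}
\begin{proof}
Fix a time, and consider an epoch of $v$ in which the lowest level reached so far is $i<S$. The epoch has had at most $\Lambda Kd(v)$ swaps with an end at $v$, all of scale at least $i$. Their total mass is at most $\Lambda d(v)/r_i$. Its latest harvest added $d(v)/r_{i+1}=d(v)/(2r_i)$ to $X(v)$. Epochs that stay at level $S$ have no relevant swaps. Summing over epochs, the total mass is at most $2\Lambda X(v)$. While $A$ is current, this is at most $4\Lambda x_A$.
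\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}(iii)]
Every vertex of $H$ is the color of smallest rank in some bundle. Let $q=2\ln(K)/K$. In expectation, at most $64Smq$ colors have rank at most $q$. A bundle contains no such color with probability $(1-q)^{K/2}\le1/K$. Hence $\E|V(H)|\le64Smq+32Sm/K=O(L^2m/K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vertex}(ii)]
We apply Lemma~\ref{lem:embed} twice. Embed the disjoint union of the $I_z$ by mapping each hub to the home of its color and each hub edge to its trail. The copies of an edge $e$ have total capacity at most $c_e$ per scale. Together with~\eqref{eq:trails}, the traffic on $e$ is at most $L^{O(1)}c_e$. This bounds $\loc$.

Embed $H$ by mapping each color to its home, and each link to $P_A$, followed by $P$, followed by the reverse of $P_{A'}$. The middle parts $P$ put traffic at most $\load_e+O(L)c_e$ on $e$. It remains to bound the traffic from the trails.

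The links that use an anchor $A$ have total capacity $O(\Lambda+L)\,x_A$. For (L1) this is Lemma~\ref{lem:degree}. There are at most two links of type (L2). There are $O(L)$ links of type (L3), since each of the at most three neighbors has $O(L)$ anchors. Links of the last two types have capacity at most $x_A$.

A particle $p$ in a bundle of weight $1/r_i$ is chosen for $A$ with probability at most
\[
\frac{1}{r_ix_A}\cdot\frac2K=\frac{2\mu_p}{x_A}.
\]
It lies in only one bundle, whose owner has $O(L)$ anchors. The expected capacity routed along $P_p$ is thus at most $L^{O(1)}\mu_p$. By~\eqref{eq:trails}, the expected traffic on $e$ is at most $L^{O(1)}c_e$.
\end{proof}

\subsection{Recovering a potential}
\label{sec:recover}

It remains to prove Theorem~\ref{thm:vertex}(i). Fix a stable state and all random choices made for $H$. Let $\mathcal P$ be the set of particles currently in boxes of scale below $S$. For a potential $y$ on $G$, define
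\[
D_1(y)=\sum_{p\in\mathcal P}\mu_p\,|\res_y(P_p)|,\qquad
D_2(y)=\sum_{e=(u,v)}\min\{c_e,X(u),X(v)\}\,|\res_y(e)|.
\]
The claim follows at once from the next two lemmas.

\begin{lemma}
\label{lem:lift}
There is a potential $y$ on $G$ with $D_1(y)+D_2(y)\le O(\Lambda)\val(H)$.
\end{lemma}

\begin{lemma}
\label{lem:glue}
Every potential $y$ on $G$ satisfies $\val(G)\le O(L)\,(\loc+D_1(y)+D_2(y))$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let $y'$ be an optimal potential of $H$, extended by zero to the other colors. For each anchor let $y_A=y'(z_A)+g(P_A)$. The residual under $y'$ of a link from $A$ to $A'$ along $P$ is then $g(P)-(y_{A'}-y_A)$. Set $y(v)=y_A$ for the current anchor $A$ of $v$, and $y(v)=0$ if $v$ has no anchor.

An edge $e$ contributes to $D_2(y)$ only if both of its ends have anchors. In that case its latest link of type (L3) has residual $\res_y(e)$ and capacity at least $\frac12\min\{c_e,X(u),X(v)\}$. So $D_2(y)\le2\val(H)$.

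A trail is a concatenation of swap paths, and each swap lies on two trails. Hence $D_1(y)$ is at most twice the sum, over the swaps of scale below $S$, of the mass times $|\res_y(P)|$, where $P$ is the path of the swap. Suppose that $P$ goes from $u$ to $v$ and that its link used the anchors $A,A'$. Then
\[
|\res_y(P)|\le|g(P)-(y_{A'}-y_A)|+|y_A-y(u)|+|y_{A'}-y(v)|.
\]
The first term is the absolute residual of that link. By telescoping, the other two are bounded by the sums of the absolute residuals of the later links of type (L2) at $u$ and at $v$. By Lemma~\ref{lem:degree}, the link that replaces an anchor $A''$ is charged a total mass of $O(\Lambda)x_{A''}$, and its capacity is $x_{A''}$. So $D_1(y)\le O(\Lambda)\val(H)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
We construct a random potential $\phi$ on $G$ and bound its expected cost. Let $\beta=4\ln(4m)=O(L)$.

\emph{Clusters.} We build a hierarchy from the top down. A cluster of scale $i$ will induce a subgraph of diameter at most $r_i$ and contain only vertices of level at most $i$. For $i\ge1$, any two of its boxes of scale $i$ are then close.

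The clusters of scale $S$ are the connected components. Their diameter is at most $\sum_e\ell_e\le2m/\cmin\le r_S$ by Lemma~\ref{lem:count}. A cluster of scale $i\ge1$ is \emph{final} if it has a box of scale $i$ that is not diverse. Otherwise all its vertices have level at most $i-1$, because no harvest is possible. We then split it into clusters of scale $i-1$. For $i\ge2$ we use Fact~\ref{fact:ldd} with $r=r_{i-1}$. For $i=1$ we split it into single vertices, which are final.

An edge is \emph{cut at scale $j$} if its ends are separated when the clusters of scale $j$ are formed. This has probability at most $\beta\ell_e/r_j$, also for $j=0$ since $\ell_e\ge r_0$. Summing over scales,
\begin{equation}
\label{eq:cutscale}
c_e\Pr[e\text{ is cut at a scale}\ge i]\le2\beta\omega_e/r_i.
\end{equation}
An edge $e=(u,v)$ can be cut only at a scale that is below $S$ and at least $j=\max\{\lev(u),\lev(v)\}$. If $j<S$, the latest harvest at $u$ shows that $X(u)\ge d(u)/r_{\lev(u)+1}\ge\omega_e/(2r_j)$, and likewise for $v$. Therefore
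\begin{equation}
\label{eq:cut}
c_e\Pr[e\text{ is cut}]\le4\beta\min\{c_e,X(u),X(v)\}.
\end{equation}

\emph{The potential.} Let $Q$ be a final cluster of scale $i\ge1$, and let $a$ be one of its boxes of scale $i$ that is not diverse. More than $K/2$ particles of $a$ have a color that occurs at least twice in $a$. Let $z_Q$ be the color of a uniformly random such particle. Let $b$ be any box of scale $i$ in $Q$. As no swap is possible, $n_{a,z}\le2n_{b,z}+1$ for all $z$. If $n_{a,z}\ge2$, this gives $n_{b,z}\ge1$ and $n_{a,z}\le3n_{b,z}$. Hence all of $Q$ belongs to $I_{z_Q}$, and
\begin{equation}
\label{eq:color}
\Pr[z_Q=z\mid\text{the clusters}]\le6n_{b,z}/K\qquad\text{for every box $b$ of scale $i$ in $Q$}.
\end{equation}
Let $h_z$ be an optimal potential of $I_z$, shifted so that $h_z(o_z)$ equals the value of $y$ at the home of $z$. Set $\phi=h_{z_Q}$ on $Q$. On clusters of scale $0$, set $\phi=y$.

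\emph{Edges that are not cut.} Such an edge $e=(u,v)$ lies in a final cluster $Q$ of some scale $i\ge1$, and its residual is its residual under $h_{z_Q}$. Apply~\eqref{eq:color} to the first box of scale $i$ at $u$. It shows that $c_e$ times the probability that $e$ lies in a cluster with $z_Q=z$ is at most six times the capacity of $e$ in $I_z$. These edges therefore have expected total cost at most $6\,\loc$.

\emph{Edges that are cut.} For these we use
\[
|\res_\phi(e)|\le|\res_y(e)|+|\phi(u)-y(u)|+|\phi(v)-y(v)|.
\]
By~\eqref{eq:cut}, the first terms contribute at most $4\beta D_2(y)$ to the expected cost.

For the other terms, fix a vertex $v$. Only final clusters of scale $1\le i<S$ matter, since $\phi(v)=y(v)$ at scale $0$, and no edge leaves a cluster of scale $S$. Let $\mathcal P_{v,i}$ be the set of particles in the $d(v)$ boxes of scale $i$ at $v$, and let $z(p)$ be the color of $p$. Condition on the clusters, and suppose that the final cluster of $v$ has scale $i$. Averaging~\eqref{eq:color} over these boxes, the conditional expectation of $|\phi(v)-y(v)|$ is at most
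\[
\frac{6}{Kd(v)}\sum_{p\in\mathcal P_{v,i}}|h_{z(p)}(v)-y(v)|.
\]
This bound depends on the clusters only through $i$. Moreover, every cut edge at $v$ was then cut at a scale at least $i$. By~\eqref{eq:cutscale}, the edges at $v$ that are cut at such scales have expected total capacity at most $2\beta d(v)/r_i$. Multiplying and summing over $v$ and $i$, the remaining terms contribute at most
\[
12\beta\sum_v\sum_{i=1}^{S-1}\sum_{p\in\mathcal P_{v,i}}\mu_p\,|h_{z(p)}(v)-y(v)|.
\]
By the shift of $h_z$, the difference $h_{z(p)}(v)-y(v)$ equals $\res_y(P_p)$ minus the residual under $h_{z(p)}$ of the hub edge of $p$. That edge has capacity $\mu_p$. The last display is thus at most $12\beta(D_1(y)+\loc)$.

Altogether, $\val(G)\le\E[\cost_G(\phi)]\le(6+12\beta)\,\loc+12\beta D_1(y)+4\beta D_2(y)$.
\end{proof}

\section{Incremental edge sparsification}
\label{sec:edge}

In this section we prove Lemma~\ref{lem:edge} and Corollary~\ref{cor:dense}. Keeping a packing of forests and sampling the remaining edges is a known way to preserve cuts~\cite{NI92,BK15,FHHP19,ADK16}. We need it to preserve the value for arbitrary gains. This can fail if a single edge is responsible for much of the value, and the flag detects that case.

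Let $\xi=1/(30L)$, $\kappa=\lceil100L/\xi^2\rceil$ and $k=\kappa L$. Round all capacities down to powers of two, which loses at most half of the value. There is a \emph{class} for each integer $j$ from $j_0=\lfloor\log\cmin\rfloor$ to $j_1=\lceil\log(M\cmax)\rceil$, and $j_1-j_0\le3L$. Each class below $j_1$ has $k$ forests, initially empty. An edge of rounded capacity $2^j$ is passed to $\fn{Insert}(e,j)$ in Algorithm~\ref{alg:edge}.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\fn{Insert}(e,j)$: the edge $e$ enters class $j$}
\label{alg:edge}
\uIf{$j=j_1$}{add $e$ to $J$ with capacity $2^j$\;}
\uElseIf{some forest of class $j$ does not connect the ends of $e$}{add $e$ to the first such forest, and to $J$ with capacity $2^j$\;}
\Else{
 call $e$ \emph{rejected} in class $j$\;
 \lIf{$e$ closes a cycle $P$ with $2^j|g(P)|>\theta/k$ in some forest of class $j$}{raise the flag}
 with probability $1/2$ call $\fn{Insert}(e,j+1)$, and otherwise drop $e$\;
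}
\end{algorithm}

In each forest, a vertex stores its root and the gain of the path from the root. Entries are created when first needed, and we relabel the smaller tree when two trees merge. Both tests then take $L^{O(1)}$ time per forest, and the total time is $ML^{O(1)}$. The bound on the range is immediate.

Let $C_j$ be the instance formed by the edges that have entered class $j$, each with capacity $2^j$. Let $Z_j$ be the set of those that were rejected. For $e\in Z_j$, let $\sigma_e=1$ if $e$ moves on and $\sigma_e=-1$ if it is dropped. Given the coins of the lower classes, $C_j$, its forests and $Z_j$ are fixed, and the signs are independent and uniform. We will show later that the following holds.

\begin{lemma}
\label{lem:halving}
Condition on the coins of the classes below $j$, and fix numbers $f_e\in[-2^j,2^j]$ for $e\in Z_j$. Obtain $C_j'$ from $C_j$ by multiplying the capacity of each $e\in Z_j$ by $1+\sigma_e$. With probability at least $1-2^{-3L}$:
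\begin{enumerate}[label=(\alph*)]
\item the capacity of every cut in $C_j'$ is within a factor $1\pm\xi$ of its capacity in $C_j$;
\item the imbalance of the flow $(\sigma_ef_e)_{e\in Z_j}$ can be cancelled by a flow of congestion at most $2\xi$ in $C_j'$.
\end{enumerate}
\end{lemma}

We first use it to prove Lemma~\ref{lem:edge}.

\begin{proof}[Proof of Lemma~\ref{lem:edge}]
The expected capacity of an edge in $J$, and in each $C_j$, is at most its capacity in $H$. By Lemma~\ref{lem:embed}, $\E[\val(J)]$ and $\E[\val(C_j)]$ are at most $\val(H)$. A flag in class $j$ implies $\val(C_j)>\theta/k$, so the flag has been raised with probability at most $3Lk\val(H)/\theta$. This proves (ii). The forests contain at most $3Lk|V(H)|$ edges, and in expectation at most one edge reaches class $j_1$. This proves (iii).

For (i), let $H_j$ consist of the edges added to $J$ in classes below $j$, the edges of $C_j$, and the input edges of rounded capacity above $2^j$. Then $H_{j_0}$ is the rounded input, so $\val(H_{j_0})\ge\theta/2$, and $H_{j_1}=J$. The instance $H_{j+1}$ is $H_j$ with $C_j$ replaced by $C_j'$. Condition on the coins of the classes below $j$. Suppose that class $j$ has raised no flag and that $\nu=\val(H_j)\ge\theta/4$. We claim that
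\begin{equation}
\label{eq:step}
\val(H_{j+1})\ge(1-5\xi)\nu\qquad\text{with probability at least }1-2^{-2L}.
\end{equation}
Since $(1-5\xi)^{3L}\ge1/2$, part (i) then follows by induction on $j$ and a union bound.

Let $f$ and $y$ be an optimal circulation and potential of $H_j$, and let $\rho_e=\res_y(e)$. The $k$ forests are edge-disjoint, so one of them contributes at most $\nu/k$ to the cost of $y$. Each $e\in Z_j$ closes a cycle in this forest, and the signed residuals along the cycle sum to its gain. As there was no flag,
\[
2^j|\rho_e|\le\theta/k+\nu/k\le5\nu/k.
\]
The numbers $2^j|\rho_e|$ for $e\in Z_j$ sum to at most $\nu$, so their squares sum to at most $5\nu^2/k$. By Hoeffding's inequality, the cost $\nu'=\nu+\sum_{e\in Z_j}\sigma_e2^j|\rho_e|$ of $y$ in $H_{j+1}$ is at least $(1-\xi)\nu$, except with probability $e^{-\xi^2k/10}\le2^{-3L}$.

Multiply $f_e$ by $1+\sigma_e$ for each $e\in Z_j$. The resulting flow is feasible in $H_{j+1}$, and by complementary slackness its inner product with $\rho$ is $\nu'$. Cancel its imbalance by Lemma~\ref{lem:halving}(b). This changes the inner product by at most $2\xi\nu'$. We obtain a circulation of congestion at most $1+2\xi$ and gain at least $(1-2\xi)(1-\xi)\nu$, which proves~\eqref{eq:step}.
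\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:halving}]
Starting from $C_j$, repeatedly delete a cut with fewer than $\kappa$ edges from a connected component, until each component is a single vertex or is $\kappa$-edge-connected. Call these components the \emph{parts}, and let $D$ be the set of deleted edges.

We first show that no edge of $D$ is rejected. For $D'\subseteq D$, let $\operatorname{rk}(D')$ be the size of a spanning forest of $D'$ after the parts are contracted. Replay the deletions on this contracted graph. Each one that meets $D'$ removes fewer than $\kappa$ edges and lowers the rank, so $|D'|\le\kappa\operatorname{rk}(D')$. Now let $D_i$ be the set of edges of $D$ outside the first $i$ forests. Forest $i+1$ connects the ends of every edge in $D_i$, so it contains at least $\operatorname{rk}(D_i)\ge|D_i|/\kappa$ edges between different parts. These edges belong to $D_i$. Hence $|D_k|\le2^L(1-1/\kappa)^{\kappa L}<1$, and every edge of $Z_j$ lies inside a part.

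Consider a cut of a part, with $w$ edges. The change in its capacity, and the net amount of $(\sigma_ef_e)$ that crosses it, are both sums of at most $w$ independent symmetric terms in $[-2^j,2^j]$. By Hoeffding's inequality, both are at most $\xi w2^j$ in absolute value, except with probability $4e^{-\xi^2w/2}$. There are at most $N=2^{2L}$ vertices. Group the cuts by $a\kappa\le w<(a+1)\kappa$ and apply Fact~\ref{fact:cuts}. The probability that the bounds fail for some cut of some part is at most
\[
N\sum_{a\ge1}N^{2a+2}\cdot4e^{-50aL}\le2^{-3L}.
\]
Otherwise (a) follows by summing over the parts. Within each part the imbalance sums to zero, and across each cut of the part it is at most $\xi/(1-\xi)\le2\xi$ times the new capacity. The max-flow min-cut theorem gives (b).
\end{proof}

Finally, we place the same sampler in front of the whole algorithm. We use the result of Sidford and Tian~\cite{ST18} that a $(1-\eps)$-approximate maximum flow in an undirected graph with polynomially bounded capacities can be computed, with high probability, in time $\tO(m+\sqrt{mn}/\eps)$.

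\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Let $\eps'=\eps/5$ and discard loops. In each phase, run a fresh copy of Algorithm~\ref{alg:edge} on the input graph, without the flag and with $\xi=\eps'/(30L)$. Lemma~\ref{lem:halving} holds for this $\xi$ with the same proof. The components of each forest refine those of the previous one. As in~\cite{GHRS25}, a binary search therefore finds the right forest, and an insertion takes $\tO(1)$ amortized time.

By Lemma~\ref{lem:halving}(a), with high probability $J$ preserves all cuts within a factor $1\pm\eps'$ at all times. Its total capacity is then at most $2mU$, so it has at most two edges in the top class and $\tO(n/\eps^2)$ edges in all. Run the monitor on $J$ and the edge $(t,s)$, with this size, threshold $\tau$ and accuracy $\eps'$. When it returns, compute a $(1-\eps')$-approximate maximum flow of the input graph by~\cite{ST18}, multiply $\tau$ by $1+\eps'$, and begin the next phase.

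In the first phase the maximum flow value is less than $(1+\eps')/(2-2\eps')<1$, hence zero. A phase with threshold $\tau$ ends with a flow of value at least $\tau(1-\eps')/(1+\eps')$. During the next phase, the maximum is less than $\tau(1+\eps')^2/(1-\eps')$. The ratio is at least $1-5\eps'=1-\eps$. Adaptivity is handled as in Theorem~\ref{thm:main}. Each of the $\tO(1/\eps)$ phases takes time $\tO(m+n/\eps^4+\sqrt{mn}/\eps)=\tO(m+n/\eps^4)$.
\end{proof}

\appendix

\section{Static approximation}
\label{app:static}

We derive Lemma~\ref{lem:static} from the following result. For a vector $b$ whose entries sum to zero, $\opt(b)$ is the least congestion of a flow with imbalance $b$.

\begin{fact}[\cite{Pen16}, building on \cite{She13,RST14}]
\label{fact:peng}
Given a connected undirected graph with $N$ vertices, $O(N)$ edges and capacity ratio $N^{O(1)}$, one can compute in time $N\log^{O(1)}N$ a matrix $R$ with $O(N)$ rows such that, with probability at least $7/8$,
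\[
\|Rb\|_\infty\le\opt(b)\le\alpha_0\|Rb\|_\infty\quad\text{for all such $b$},\qquad\alpha_0=O(\log^4N).
\]
Products with $R$ and $R^\top$ take $O(N)$ time. Given such a matrix and any $b$, a flow with imbalance $b$ and congestion at most $2\opt(b)$ can be computed in time $N\log^{O(1)}N$.
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
We first reduce the range. Decompose an optimal circulation into cycles that follow its direction on every edge. Put a cycle into group $j$ if its smallest capacity lies in $[2^j,2^{j+1})$. One of the $O(L)$ groups has gain $\Omega(\val(G)/L)$. The cycles of group $j$ carry at most $m2^{j+1}$ flow in total. Their sum thus remains feasible if we delete the edges of capacity below $2^j$ and cap the other capacities at $m2^{j+1}$.

It suffices to find an $8$-approximation, with probability $7/8$, in each of these instances. We return the best answer that is a feasible circulation, or zero if there is none. After joining components by bridges and subdividing every edge twice, Fact~\ref{fact:peng} applies. From now on $G$ denotes one such instance, and we assume that $R$ is as promised.

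Let $D=\sum_ec_e|g_e|$, which is at least $\val(G)$. We repeatedly replace $g$ by $\res_y$ for some potential $y$ in order to decrease $D$. First choose $y$ with zero residual on a maximum-capacity spanning tree. Every other edge $e$ can send $c_e$ units around its fundamental cycle, so afterwards $D\le|E|\val(G)$. If $D=0$, return zero.

Let $\eta=1/(16\alpha_0)$ and $T=\lceil\ln(2N')/\eta^2\rceil$, where $N'$ is the number of rows of $R$. For $j=1,\dots,T$, compute
\[
q_j=\pi_\eta(x_1+\dots+x_{j-1}),\quad y_j=2\alpha_0D\,R^\top q_j,\quad f_{j,e}=c_e\operatorname{sign}(\res_{y_j}(e)),\quad x_j=RB^\top f_j.
\]
Since $f_j$ is feasible, $\|x_j\|_\infty\le1$. Also $\cost_G(y_j)=g^\top f_j-2\alpha_0D\,q_j^\top x_j$. If this is at most $D/2$ for some $j$, replace $g$ by $\res_{y_j}$ and start over. This happens at most $\log|E|$ times.

Otherwise let $\bar f$ be the average of the $f_j$, and let $\nu=2\alpha_0\|RB^\top\bar f\|_\infty$. By Fact~\ref{fact:mwu},
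\[
g^\top\bar f\ge D/2+2\alpha_0D\big(\|RB^\top\bar f\|_\infty-2\eta\big)=D/4+\nu D.
\]
Since $g^\top\bar f\le D$, we have $\nu\le1$. By Fact~\ref{fact:peng}, we can cancel the imbalance of $\bar f$ with a flow of congestion at most $\nu$, whose gain is at least $-\nu D$. The sum is a circulation of congestion at most $2$ and gain at least $D/4$. Half of it is the required $8$-approximation.
\end{proof}

\section{Multiplicative weights and decompositions}
\label{app:tools}

\begin{proof}[Proof of Fact~\ref{fact:mwu}]
The norm bound follows from $|\sinh a|\le\cosh a$. For $|b|\le1$ we have $e^b\le1+b+b^2$, and hence $\cosh(a+b)\le(1+b^2)\cosh a+b\sinh a$. Let $s_j=x_1+\dots+x_j$ and $\Phi_j=\sum_i\cosh(\eta s_{j,i})$. Then
\[
\Phi_j\le\Phi_{j-1}\exp\big(\eta^2+\eta\,\pi_\eta(s_{j-1})^\top x_j\big).
\]
The claim follows from $\Phi_0=N$ and $\Phi_T\ge\frac12e^{\eta\|s_T\|_\infty}$.
\end{proof}

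\begin{proof}[Proof of Fact~\ref{fact:ldd}]
Repeatedly remove a ball around some vertex of the remaining graph. Its radius $Y$ is exponential with rate $\lambda=2\ln(2N)/r$, conditioned on $Y\le r/2$. Each ball induces a subgraph of diameter at most $r$. Suppose that both ends of $e$ remain, and that the nearer one is at distance $a\le r/2$ from the center. This step cuts $e$ with probability at most
\[
\lambda\ell_e\,\frac{e^{-\lambda a}}{1-1/(2N)}=\lambda\ell_e\Big(\Pr[Y\ge a]+\frac1{2N-1}\Big).
\]
The event $Y\ge a$ removes an end of $e$, so it occurs in at most one such step. There are at most $N$ steps, so $e$ is cut with probability at most $2\lambda\ell_e$.
\end{proof}

\end{document}
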